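\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\DMe}{\mathsf{DM}^{\textup{eff}}}
\newcommand{\DMo}{\mathsf{DM}^{\textup{o}}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\sss}{\mathfrak{S}}

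\begin{document}

\title[Theta divisors and Birational motives]
{Theta divisors and Birational motives: Serre's conjecture in dimension at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

This paper concerns the motive of a theta divisor, with arbitrary
singularities, modulo the Lefschetz motive $\LL$. We compute it for all
abelian varieties of dimension at most five in characteristic zero, and
deduce a conjecture of Serre in that range.

\vspace{2mm}

A {\it theta divisor} on an abelian variety $A$ over a field $k$ is an
effective divisor which defines a principal polarization. One abelian variety
may carry quite different theta divisors, for instance a smooth one and a
reducible one. Nevertheless Serre conjectured that {\it for two theta
divisors $\Theta$ and $\Theta'$ on $A$, the difference of their motives is
divisible by $\LL$}; see \cite[Introduction and Remarks 6.6]{BBE}.
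Berthelot, Bloch and Esnault proved the consequence for point counts,
$|\Theta(\mathbb{F}_q)|\equiv|\Theta'(\mathbb{F}_q)| \bmod q$, by means of
Witt vector cohomology \cite[Theorem 1.4]{BBE}. Heinloth \cite{He} showed
that the congruence fails in the Grothendieck ring of varieties, so one has
to work with motives.

For $g=\dim A\le 3$ the problem is elementary: $(A,\Theta)$ is geometrically
a product of Jacobians, whose theta divisors are images of symmetric powers
of curves. For $g\ge4$ even the cohomological form of the problem, for smooth
$\Theta$, leads to the general Hodge conjecture, namely to the assertion that
the part of $H^{g-1}(\Theta)$ not coming from $A$ is supported on a divisor.
For generic $(A,\Theta)$ this was proved by Izadi and van Straten \cite{IS}
when $g=4$, and by Izadi, Tam\'as and Wang \cite{ITW} when $g=5$. Diaz
\cite{Di} constructed the corresponding summand of the Chow motive of a
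smooth $\Theta$, and for $g=4$ he determined it under a hypothesis on
zero-cycles. These works leave the motivic statement open for $g=4,5$.
Moreover, Serre's conjecture is a statement about special abelian varieties,
since the generic one has only one principal polarization. Their theta
divisors may be singular, and the motive of a singular fibre is not obtained
by specializing the motive of the generic fibre.

\vspace{2mm}

Let $M(X)$ be the Voevodsky motive of a proper $k$-scheme $X$, with rational
coefficients. A morphism of effective geometric motives is a
{\it congruence} if its cone has the form $\LL\otimes N$ with $N$ effective.
Let $M(A)=\bigoplus_{i=0}^{2g}M_i(A)$ be the Chow--K\"unneth decomposition
and put $M_{<g}(A)=\bigoplus_{i<g}M_i(A)$. We study the following condition
on $(A,\Theta)$:
\[
\tag{S}
u_\Theta:M(\Theta)\to M(A)\to M_{<g}(A)\quad\text{is a congruence.}
\]
The target does not depend on $\Theta$, so (S) is a precise form of Serre's
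prediction. Our main result is as follows.

\begin{Theorem}
\label{main}
Let $\Theta$ be a theta divisor on an abelian variety $A$ of dimension $g$
over a field of characteristic zero. Suppose that $g\le5$, or more generally
that $(A,\Theta)$ lies in the closure of the locus of Prym varieties in the
moduli space. Then \textup{(S)} holds.
\end{Theorem}

The divisor $\Theta$ may be singular or reducible. The Grothendieck group of
effective geometric motives is that of effective Chow motives \cite{Bo}.
Hence we obtain:

\begin{Corollary}
\label{serre}
Let $\Theta,\Theta'$ be theta divisors on an abelian variety of dimension at
most five over a field $k$ of characteristic zero. Then
\[
[M(\Theta)]-[M(\Theta')]\in\LL\cdot K_0(\mathsf{Chow}^{\textup{eff}}(k)_{\QQ}).
\]
\end{Corollary}

We do not prove the conjecture in all dimensions. For each $g$ we reduce (S),
for all theta divisors in characteristic zero, to a statement about
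zero-cycles on a single smooth complex variety (Corollary~\ref{reduction}).
In positive characteristic we treat only smooth theta divisors with $g\le5$
(Corollary~\ref{charp}).

\vspace{1mm}

The proof has two parts.

\begin{itemize}
\item For a Prym variety we compute, in two ways, the motive of the variety
of divisors lying over canonical divisors. The finite-dimensionality of
motives of abelian varieties lets us cancel the extra terms, and (S) follows.

\item We prove, in every dimension, that (S) passes from the generic member
of a family, if it is geometrically irreducible, to all members
(Theorem~\ref{special}). For this we decompose the diagonal over the base.
That argument needs a smooth total space, and the total space of a family of
theta divisors is only klt. The minimal model program shows that resolving
klt singularities changes no fibre modulo $\LL$.
\end{itemize}

\vspace{1mm}

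The paper is arranged as follows. Section 2 collects the facts on motives and
congruences that we use. Section 3 contains the cancellation argument and the
case of Prym varieties. In Section 4 we prove the specialization theorem and
Theorem~\ref{main}. The result on klt singularities, Theorem~\ref{klt}, is
used in Section 4 but does not involve abelian varieties, so its proof is
postponed to Section 5.

\section{Notation and conventions}

Fields have characteristic zero, except in Corollary~\ref{charp}. Schemes are
separated and of finite type over a field, and varieties are integral.
Resolutions are projective morphisms. Motives and Chow groups have rational
coefficients. For singularities of pairs we follow \cite{KM}. A normal
variety $X$ is {\it of klt type} if $(X,\Delta)$ is klt for some effective
$\QQ$-divisor $\Delta$.

\subsection{Motives}
We write $\DM(S)$ for the category of constructible rational motives over
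$S$, with its six operations \cite{CD}. We use continuity: a finite diagram
of motives over a filtered colimit of rings comes from some stage. For
$p:X\to\Spec k$ put $M^c(X)=p_*p^!\one=(p_!\one)^\vee$. If $X$ is proper this
is $M(X)$. It depends only on $X_{\textup{red}}$, is covariant for proper
maps, and has localization triangles. If a finite group $G$ acts on a
projective scheme $X$, then $M(X/G)=M(X)^G$. We put $\LL=\one(1)[2]$.

Let $\DMe(k)\subset\DM(k)$ be the thick subcategory generated by the motives
of smooth projective varieties. It contains every $M^c(X)$. Let $\DMo(k)$ be
the idempotent completion of the Verdier quotient
$\DMe(k)/\LL\otimes\DMe(k)$. A congruence is a morphism of $\DMe(k)$ which
becomes invertible in $\DMo(k)$. We write $M\equiv N$ if $M$ and $N$ are
isomorphic in $\DMo(k)$. By Kahn and Sujatha \cite{KS}, for smooth projective
varieties $X$ and $Y$ we have
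\begin{equation}
\label{ks}
\Hom_{\DMo(k)}(M(X),M(Y))=\CH_0(Y_{k(X)}),
\end{equation}
and the map from $\Hom(M(X),M(Y))=\CH_{\dim X}(X\times Y)$ to this group is
restriction to the generic point of $X$. In particular that map is
surjective.

\begin{Lemma}
\label{descent}
Let $K/k$ be a field extension. A morphism of $\DMe(k)$ is a congruence if
and only if its base change to $K$ is one.
\end{Lemma}

\begin{proof}
Only the ``if'' part needs an argument. Let $N$ be the cone. Then $N_K$ is
built by finitely many shifts, cones and retracts from objects
$\LL\otimes M(W)$ with $W$ smooth and projective over $K$. By continuity the
same holds over a finitely generated $k$-subalgebra of $K$. It therefore
holds over the residue field $k'$ of a maximal ideal. The extension $k'/k$ is
finite, and $N$ is a retract of the direct image of $N_{k'}$. Thus
$N\in\LL\otimes\DMe(k)$.
\end{proof}

\subsection{Acyclic morphisms}

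\begin{Definition}
A proper $k$-scheme $F$ is {\it $\LL$-acyclic} if $M(F)\to\one$ is a
congruence. A proper morphism $Y\to X$ is {\it $\LL$-acyclic over a subset}
$\Sigma\subset X$ if $Y_x$ is $\LL$-acyclic over $k(x)$ for every point
$x\in\Sigma$, closed or not. When $\Sigma=X$ we omit it.
\end{Definition}

By Lemma~\ref{descent} the condition can be tested on geometric fibres, and
it is stable under base change. Projective spaces are $\LL$-acyclic.

\begin{Lemma}
\label{fibres}
If $f:Y\to X$ is $\LL$-acyclic, then $M^c(Y)\to M^c(X)$ is a congruence. If
moreover $X\to S$ is proper and $s\in S$, then $M(Y_s)\to M(X_s)$ is a
congruence, so that $Y_s$ is $\LL$-acyclic if and only if $X_s$ is.
\end{Lemma}

\begin{proof}
The second assertion is the first one for $Y_s\to X_s$. By localization and
noetherian induction it suffices to prove the first over some nonempty open
subset of $X$. So let $X$ be integral with generic point $\eta$, and let $E$
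be the cone of $\one_X\to f_*\one_Y$. Up to shift, $E_\eta$ is dual to the
cone of $M(Y_\eta)\to\one$. Hence it lies in the thick subcategory generated
by finitely many objects $q_*\one(-1)$ with $q:W\to\eta$ smooth and
projective. After shrinking $X$, the same is true of $E$, with smooth
projective morphisms $q:W\to X$. Apply $p_!$ for $p:X\to\Spec k$ and dualize.
The cone of $M^c(Y)\to M^c(X)$ then lies in the thick subcategory generated
by the objects $M^c(W)(1)$.
\end{proof}

\subsection{Abelian varieties}
\label{abvar}
Let $A$ be an abelian variety of dimension $g$. We use the following facts.

\begin{itemize}
\item $M(A)=\bigoplus_iM_i(A)$, where multiplication by $n$ acts on $M_i(A)$
as $n^i$. The same decomposition exists for abelian schemes \cite{DM}.
Moreover $M_i(A)\simeq\Sym^iM_1(A)$ \cite{Ku2}.

\item Intersection with a symmetric ample class $\theta$ maps $M_i(A)$ to
$M_{i-2}(A)\otimes\LL$. For $i\le g$ the map
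$\theta^{g-i}:M_{2g-i}(A)\to M_i(A)\otimes\LL^{g-i}$ is an isomorphism
\cite{Ku1}. In particular $M(A)\equiv M_{\le g}(A)$.

\item Let $V$ be a finite direct sum of motives $M_i(A)$. Then $V$ is
finite-dimensional in the sense of Kimura, so its numerically trivial
endomorphisms are nilpotent \cite[Proposition 7.5]{Ki}. Thus $\End(V)$ has a
nil ideal with finite-dimensional quotient.
\end{itemize}

\section{Theta divisors of Prym varieties}

The aim of this section is the following special case of Theorem~\ref{main}.

\begin{Theorem}
\label{prym}
Let $\pi:\tC\to C$ be an \'etale double cover of smooth connected projective
curves over an algebraically closed field, where $C$ has genus $g+1\ge2$.
Then the Prym variety $(P,\Xi)$, which has dimension $g$, satisfies
\textup{(S)}.
\end{Theorem}

\subsection{}
We first show that an abstract stable isomorphism is enough for (S).

\begin{Lemma}
\label{cancel}
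Let $\Theta$ be a theta divisor on an abelian variety $A$ of dimension $g$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The morphism $u_\Theta$ has a right inverse.
\item If $M(\Theta)\oplus T\equiv M_{<g}(A)\oplus T$ for some finite direct
sum $T$ of motives $M_i(A)$, then \textup{(S)} holds.
\end{enumerate}
In particular \textup{(S)} is unchanged when $\Theta$ is translated.
\end{Lemma}

\begin{proof}
(i) Write $[\Theta]=\theta+\delta$ in $\CH^1(A)$, with $\theta$ symmetric and
$\delta$ antisymmetric. By Section~\ref{abvar}, for $i<g$ the map
$\theta:M_{i+2}(A)\otimes\LL^{-1}\to M_i(A)$ has a right inverse. Let
$\sigma:M_{<g}(A)\to M(A)\otimes\LL^{-1}$ be the sum of these right inverses.
Intersection with $[\Theta]$ is a map $M(A)\otimes\LL^{-1}\to M(A)$. It
factors through $M(\Theta)$, by means of the Gysin maps to resolutions of the
components of $\Theta$. Compose it with $\sigma$ and with the projection to
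$M_{<g}(A)$. Since $[n]^*\delta=n\delta$, the map $\delta\sigma$ sends
$M_i(A)$ to $M_{i+1}(A)$. The composite is therefore the identity plus a
nilpotent endomorphism. It is invertible and factors through $u_\Theta$.

(ii) By (i) we can write $M(\Theta)=M_{<g}(A)\oplus N$, with $u_\Theta$ the
projection. Put $V=M_{<g}(A)\oplus T$. Then $V\oplus N\equiv V$. So there are
$a,b\in R=\End_{\DMo}(V)$ with $ab=1$ such that $N$ is the image of the
idempotent $1-ba$. By \eqref{ks} the ring $R$ is a quotient of $\End(V)$, so
it has a nil ideal with finite-dimensional quotient. In that quotient $ba=1$.
The idempotent $1-ba$ is then nilpotent, hence zero. Thus $N\equiv0$.

The last assertion is the case $T=0$ of (ii).
\end{proof}

\subsection{}
We recall Mumford's description of $(P,\Xi)$ \cite{Mu1}, \cite{Mu2}. Let
$\iota$ be the covering involution and put $n=2g$. The line bundles $L$ of
degree $n$ on $\tC$ with norm $\omega_C$ form two translates $P^+$ and $P^-$
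of $P$, on which $h^0(L)$ is even and odd respectively. For $x\in\tC$, the
map $L\mapsto L(\iota x-x)$ exchanges $P^+$ and $P^-$. Up to translation,
$\Xi$ is the reduced divisor $\{L\in P^+: h^0(L)>0\}$.

\begin{proof}[Proof of Theorem~\ref{prym}]
All schemes in this proof carry the reduced structure. Put
\[
Y=\{(x_1,\ldots,x_n)\in\tC^n:\ \pi x_1+\cdots+\pi x_n\in|\omega_C|\},
\qquad X=Y/\sss_n\subset\tC^{(n)}.
\]
The Abel map sends $X$ onto $\Xi\sqcup P^-$, and its fibres are complete
linear systems. By Lemma~\ref{fibres},
\begin{equation}
\label{first}
M(X)\equiv M(\Xi)\oplus M_{\le g}(P).
\end{equation}

The group $(\ZZ/2)^n\rtimes\sss_n$ acts on $Y$, the generator $\iota_i$
acting by $\iota$ on the $i$-th coordinate. For $I\subset\{1,\ldots,n\}$, let
$N_I$ be the summand of $M(Y)$ on which $\iota_i=-1$ for $i\in I$ and
$\iota_i=1$ for $i\notin I$. Then
\[
M(X)=\bigoplus_{j=0}^nT_j,\qquad
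T_j=\Bigl(\bigoplus_{|I|=j}N_I\Bigr)^{\sss_n}
\simeq (N_{\{1,\ldots,j\}})^{\sss_j\times\sss_{n-j}}.
\]
The scheme $Y$ is the disjoint union of the inverse images $Y^\pm$ of
$P^\pm$. Let $\varepsilon$ be the involution of $M(Y)$ which is $\pm1$ on
$M(Y^\pm)$. It commutes with $\sss_n$. It anticommutes with each $\iota_i$,
because $\iota_i$ exchanges $Y^+$ and $Y^-$. Hence $\varepsilon$ carries
$N_I$ to the summand indexed by the complement of $I$, and
$T_j\simeq T_{n-j}$.

Now let $j\le g$. The quotient of $Y$ by $(\ZZ/2)^{n-j}\rtimes\sss_{n-j}$,
acting on the last $n-j$ coordinates, is
\[
Z_j=\{(x_1,\ldots,x_j,D)\in\tC^j\times C^{(n-j)}:\
\pi x_1+\cdots+\pi x_j+D\in|\omega_C|\}.
\]
The fibres of $Z_j\to\tC^j$ are the linear systems
$|\omega_C(-\sum\pi x_i)|$. They are nonempty, since $h^0(\omega_C)=g+1>j$.
Thus $M(Z_j)\to M(\tC)^{\otimes j}$ is a congruence, and it is equivariant
for $(\ZZ/2)^j\rtimes\sss_j$. On both sides take the summand on which every
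$\iota_i$ is $-1$ and $\sss_j$ acts trivially. A direct summand of a
congruence is a congruence, and the anti-invariant part of $M(\tC)$ is
$M_1(P)$. We obtain $T_j\equiv\Sym^jM_1(P)\simeq M_j(P)$. Summing over
$0\le j\le 2g$ gives
\begin{equation}
\label{second}
M(X)\equiv M_{<g}(P)\oplus M_{\le g}(P).
\end{equation}
The theorem follows from \eqref{first}, \eqref{second} and
Lemma~\ref{cancel}.
\end{proof}

\begin{Remark}
The two halves of $X$ are special subvarieties in the sense of Welters and
Beauville \cite{Be2}. The method of decomposing a cover of a symmetric power
by characters, and using that linear systems are projective spaces, goes back
to Deligne's proof of unramified geometric class field theory. Schoen
\cite{Sc} applied it to algebraic cycles.
\end{Remark}

\section{Theta divisors in families}

In this section $S$ is a smooth quasi-projective variety of dimension $m$
over $k$, with generic point $\eta$. A {\it family of theta divisors} is a
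projective abelian scheme $\cA\to S$ with a relative effective Cartier
divisor $\cT\subset\cA$ whose fibres are theta divisors.

\begin{Theorem}
\label{special}
Let $(\cA,\cT)$ be a family of theta divisors over $S$, of any relative
dimension. Suppose that $\cT_\eta$ is geometrically irreducible and that
$(\cA_\eta,\cT_\eta)$ satisfies \textup{(S)}. Then $(\cA_s,\cT_s)$ satisfies
\textup{(S)} for every point $s\in S$.
\end{Theorem}

\subsection{}
\label{smoothcase}
We begin with smooth total spaces. The argument is a motivic form of the
relative decomposition of the diagonal which Fakhruddin and Rajan \cite{FR},
following Bloch and Srinivas \cite{BS}, used to count points on singular
fibres.

Let $k$ be algebraically closed. For a proper morphism $a:X\to S$ put
$H(X)=a_*a^!\one_S$. For a closed point $i:\{s\}\hookrightarrow S$ put
$\Phi_s=i^!(-)\otimes\LL^m$. By base change and purity,
\[
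H(X)_\eta=M(X_\eta),\qquad \Phi_s(H(X))=M(X_s),
\]
naturally in $X$. If $X$ is smooth over $k$ of pure dimension $d$, then
$H(X)=a_*\one_X\otimes\LL^{d-m}$. In that case, for $Y$ proper over $S$,
adjunction and base change give
\begin{equation}
\label{hom}
\Hom(H(X)\otimes\LL^c,H(Y))=\CH_{d+c}(X\times_SY),
\end{equation}
compatibly with restriction to $\eta$; see \cite{Ji}. If $h:D\to X$ is proper
and $D$ is smooth of dimension $d-c$, the unit $\one_X\to h_*\one_D$ gives a
map $H(X)\to H(D)\otimes\LL^c$. Under \eqref{hom}, composition with this map
is the push-forward $\CH_d(D\times_SY)\to\CH_d(X\times_SY)$.

\begin{Proposition}
\label{spread}
Let $X$ and $Y$ be smooth varieties over $k$, projective and dominant over
$S$. Let $u$ be a morphism from a direct summand of $H(X)$ to a direct
summand of $H(Y)$. If $u_\eta$ is a congruence, then $\Phi_s(u)$ is a
congruence for every closed point $s$.
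\end{Proposition}

\begin{proof}
Let $\varphi\in\End(H(X))$ be such that $\varphi_\eta$ vanishes in
$\DMo(k(\eta))$. We claim that $\Phi_s(\varphi)$ vanishes in $\DMo(k)$.

Put $d=\dim X$ and view $\varphi$ in $\CH_d(X\times_SX)$. By \eqref{ks},
applied to the smooth projective variety $X_\eta$, this class is zero on the
generic fibre of the first projection $X\times_SX\to X$. It therefore comes
from $\CH_d(Z\times_SX)$ for some closed subset $Z\subsetneq X$. Let $D_j$ be
resolutions of the components of $Z$, and put $c_j=d-\dim D_j\ge1$. The map
$\coprod_jD_j\times_SX\to Z\times_SX$ is proper and surjective, so it is
surjective on rational Chow groups. Hence $\varphi$ factors through
$\bigoplus_jH(D_j)\otimes\LL^{c_j}$. Then $\Phi_s(\varphi)$ factors through
$\bigoplus_jM((D_j)_s)\otimes\LL^{c_j}$, which proves the claim. The same
holds with $Y$ in place of $X$.

By \eqref{ks}, the inverse of $u_\eta$ in $\DMo(k(\eta))$ is represented by a
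cycle on $Y_\eta\times X_\eta$. Take its closure in $Y\times_SX$ and compose
with the two projectors. We obtain a morphism $v$, in the direction opposite
to $u$, such that $(vu-1)_\eta$ and $(uv-1)_\eta$ vanish in $\DMo(k(\eta))$.
Extend $vu-1$ and $uv-1$ by zero to $H(X)$ and $H(Y)$, and apply the claim.
It shows that $\Phi_s(v)$ is inverse to $\Phi_s(u)$ in $\DMo(k)$.
\end{proof}

\begin{Corollary}
\label{rc}
A projective morphism $X\to S$ of smooth quasi-projective varieties with
rationally connected geometric generic fibre is $\LL$-acyclic. This applies
in particular to birational morphisms.
\end{Corollary}

\begin{proof}
After extending $k$ it suffices to treat closed points
(Lemma~\ref{descent}). Let $F$ be the geometric generic fibre. Then
$\CH_0(F_K)=\QQ$ for every extension $K$ of its base field, so
$\End_{\DMo}(M(F))=\QQ$ by \eqref{ks}. The split epimorphism $M(F)\to\one$ is
thus a congruence. By Lemma~\ref{descent} so is $M(X_\eta)\to\one$. Apply
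Proposition~\ref{spread} to $H(X)\to H(S)$.
\end{proof}

\subsection{}
Next we control the singularities of $\cT$. We keep $k$ algebraically closed.

\begin{Lemma}
\label{total}
If $\cT_\eta$ is geometrically irreducible, then $\cT$ is a normal variety
with klt singularities.
\end{Lemma}

\begin{proof}
The divisor $\cT$ is flat over $S$, hence irreducible. An irreducible theta
divisor is normal with rational singularities \cite[Theorem 1]{EL}, hence
canonical, as it is Gorenstein. So $(\cA,\cT)$ is plt over a dense open
subset of $S$, by \cite[Theorem 5.50]{KM}.

For every closed point $s$ the pair $(\cA_s,\cT_s)$ is log canonical
\cite[Theorem 17.13]{Ko}. Let $t_1,\ldots,t_m$ be local coordinates at $s$,
and let $H_i\subset\cA$ be the divisor of $t_i$. Applying inversion of
adjunction \cite{Ka} $m$ times, we see that $(\cA,\cT+\sum H_i)$ is log
canonical near $\cA_s$. Thus $(\cA,\cT)$ is log canonical, and none of its
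log canonical centres meeting $\cA_s$ is contained in $H_1$.

If some centre did not dominate $S$, we could take for $s$ a smooth point of
its image, and for $t_1$ a coordinate vanishing on that image. This is a
contradiction. So all centres dominate $S$, and $(\cA,\cT)$ is plt. The lemma
follows from \cite[Theorem 5.50, Proposition 5.51]{KM}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{special}]
By Lemma~\ref{descent} we may extend $k$ and pass to a component of $S$. So
we assume that $k$ is algebraically closed and that $s$ is a closed point.
Let $Y\to\cT$ be a resolution. It is $\LL$-acyclic by Lemma~\ref{total} and
Theorem~\ref{klt}. By Lemma~\ref{fibres}, the map $M(Y_t)\to M(\cT_t)$ is a
congruence for every $t\in S$.

Let $g$ be the relative dimension of $\cA$, and let
$H(\cA)=\bigoplus H_i(\cA)$ be the decomposition of \cite{DM}. Restriction to
$\eta$ and $\Phi_s$ carry it to the decompositions of $M(\cA_\eta)$ and
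$M(\cA_s)$, because they respect the action of multiplication by $n$.
Consider
\[
u:H(Y)\to H(\cA)\to\bigoplus_{i<g}H_i(\cA).
\]
The map $u_\eta$ is the composite of $M(Y_\eta)\to M(\cT_\eta)$ with
$u_{\cT_\eta}$, so it is a congruence. By Proposition~\ref{spread} so is
$\Phi_s(u)$, which is the composite of $M(Y_s)\to M(\cT_s)$ with $u_{\cT_s}$.
Therefore $u_{\cT_s}$ is a congruence.
\end{proof}

\subsection{}
We can now prove the main result. Over an algebraically closed field $k$,
consider the moduli scheme of principally polarized abelian varieties of
dimension $g$ with a symplectic level $3$ structure. The symmetric theta
divisors inducing the polarization form a finite \'etale cover of it. Let
$S_g$ be a connected component of this cover. It is smooth and
quasi-projective, and it carries a family of theta divisors. Every theta
divisor in dimension $g$ over an algebraically closed extension of $k$ is a
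translate of a geometric fibre of this family.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{descent} we may assume that $k$ is algebraically closed. Let
$\mathcal{P}_g$ be the closure of the Prym locus in the coarse moduli space.
It is irreducible, it contains the Jacobians, and it is the whole moduli
space for $g\le5$ (Wirtinger; see \cite{Be1}). Since it contains the
Jacobians, its generic point has a geometrically irreducible theta divisor.

By Lemma~\ref{cancel} we may translate $\Theta$, and so assume that
$(A,\Theta)$ is the fibre over a point of $S_g$. Let $Z$ be an irreducible
component, through this point, of the inverse image of $\mathcal{P}_g$ in
$S_g$. The variety $S_g$ is finite and surjective over the coarse moduli
space, which is normal. By going down, $Z$ dominates $\mathcal{P}_g$.

Let $S\to Z$ be a resolution, and pull the family back to $S$. Its geometric
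generic fibre is a Prym variety with irreducible theta divisor. By
Theorem~\ref{prym} and Lemmas~\ref{cancel} and~\ref{descent}, the generic
fibre satisfies (S). By Theorem~\ref{special} so does $(A,\Theta)$.
\end{proof}

Let $I\subset\CH_0(A)$ be the ideal of cycles of degree zero for the
Pontryagin product. Then $\CH_0(M_{<g}(A))=\CH_0(A)/I^{*g}$ by \cite{Be3}.

\begin{Corollary}
\label{reduction}
For each $g\ge 1$ the following are equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item Every theta divisor on an abelian variety of dimension $g$ over a field
of characteristic zero satisfies \textup{(S)}.
\item For a very general complex $(A,\Theta)$ of dimension $g$, the map
$\CH_0(\Theta)\to\CH_0(A)/I^{*g}$ is injective.
\end{enumerate}
\end{Corollary}

\begin{proof}
Take $S_g$ over $\overline{\QQ}$. Let $K$ be its function field and
$(A_0,\Theta_0)$ the generic fibre. The divisor $\Theta_0$ is smooth, by
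Andreotti and Mayer \cite{AM}. Up to translation, a very general complex pair
is the base change of $(A_0,\Theta_0)$ along an embedding $K\subset\CC$.
By Lemma~\ref{cancel} we have $M(\Theta_0)=M_{<g}(A_0)\oplus N$ for a Chow
motive $N$, and (ii) says that $\CH_0(N_\CC)=0$. By \eqref{ks} this follows
from (i).

Conversely, assume (ii) and extend $K\subset\CC$ to $K(\Theta_0)$. Rational
Chow groups inject under field extensions, so $\CH_0(N_{K(\Theta_0)})=0$. By
\eqref{ks} the projection $M(\Theta_0)\to N$ vanishes in $\DMo(K)$, and
$N\equiv0$. Now (i) follows from Theorem~\ref{special} for $S_g$, together
with Lemmas~\ref{descent} and~\ref{cancel}.
\end{proof}

\begin{Corollary}
\label{charp}
Let $\Theta$ be a smooth theta divisor on an abelian variety $A$ of dimension
$g\le5$ over a perfect field $k$ of characteristic $p>0$. Then
$M(\Theta)\simeq M_{<g}(A)\oplus(\LL\otimes N)$ for an effective Chow motive
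$N$.
\end{Corollary}

\begin{proof}
The principally polarized variety $A$ lifts to the Witt ring $W(k)$. The
rigidified line bundles inducing the polarization form a smooth
$W(k)$-scheme, so $\mathcal{O}(\Theta)$ lifts. Its section lifts as well,
since $H^1(A,\mathcal{O}(\Theta))=0$. Let $(A',\Theta')$ be the generic fibre
of the lift.

By Theorem~\ref{main}, Lemma~\ref{cancel} and \eqref{ks}, the map
$u_{\Theta'}$ has a right inverse $v'$ such that $1-v'u_{\Theta'}$ is
represented by a cycle on $Z'\times\Theta'$, with $Z'\subsetneq\Theta'$
closed. Specialize these correspondences. We obtain a right inverse $v$ of
$u_\Theta$ such that the projector $1-vu_\Theta$ is supported on
$Z\times\Theta$, with $Z\subsetneq\Theta$ closed. Let $D_j$ be smooth
projective alterations of the components of $Z$ \cite{dJ}. The projector
factors through $\bigoplus_j M(D_j)\otimes\LL^{c_j}$ with
$c_j=g-1-\dim D_j\ge1$. Its image is a summand of this motive.
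\end{proof}

\section{Klt singularities}

\subsection{}
In this section the base field is algebraically closed of characteristic
zero. From Section 4 we use only Corollary~\ref{rc}. Our goal is to extend it
to singular varieties.

\begin{Theorem}
\label{klt}
Let $f:Y\to X$ be a projective surjective morphism of quasi-projective
varieties of klt type, with rationally connected geometric generic fibre.
Then $f$ is $\LL$-acyclic. In particular, every resolution of a
quasi-projective variety of klt type is $\LL$-acyclic.
\end{Theorem}

The strategy of following a fibre through the steps of a minimal model
program is due to de Fernex, Koll\'ar and Xu \cite{dFKX}, who applied it to
dual complexes. Closely related results for varieties of klt type are in
Burke--Popa--Shen \cite{BPS} and in Burke \cite{Bu}; the latter studies dual
complexes and other invariants under exactly these morphisms. We need a
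statement about the motive of each fibre, and we give a complete proof of it.

We use adjunction and the following results.

\begin{itemize}
\item[(a)] A projective klt pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample is
rationally connected \cite{Zh}.

\item[(b)] Let $(Y,\Delta)$ be a projective klt pair, and let $Y\to X$ be a
surjection with connected fibres onto a normal projective variety. If
$K_Y+\Delta$ is $\QQ$-linearly equivalent to a pull-back from $X$, then $X$
is of klt type \cite[Theorem 0.2]{Am}.

\item[(c)] Let $(W,B)$ be a $\QQ$-factorial dlt pair, projective and
birational over a normal variety $Y$. Suppose that $K_W+B$ is $\QQ$-linearly
equivalent over $Y$ to an effective exceptional divisor $F$. Then a
$(K_W+B)$-minimal model program over $Y$ with scaling of an ample divisor
terminates and contracts $F$ \cite[Theorem 3.4]{Bi}.

\item[(d)] Let $x$ be a closed point of a klt pair $(X,\Delta)$ with
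$\dim X\ge2$. There is a projective birational morphism $\mu:Y\to X$, an
isomorphism away from $x$, with the following properties. The reduced fibre
over $x$ is a prime $\QQ$-Cartier divisor $E$, the pair
$(Y,E+\mu_*^{-1}\Delta)$ is plt, and $-(K_Y+E+\mu_*^{-1}\Delta)$ is
$\mu$-ample \cite[Lemma 1]{Xu}.
\end{itemize}

\subsection{}
Let $(\mathrm{F}_d)$ be the assertion of Theorem~\ref{klt} for $\dim Y\le d$,
and let $(\mathrm{R}_d)$ be its special case for resolutions. Both are meant
over all algebraically closed fields of characteristic zero.

Any two resolutions of a variety are dominated by a third. So, by
Corollary~\ref{rc} and Lemma~\ref{fibres}, the $\LL$-acyclicity of a
resolution over a given point does not depend on the resolution.

Moreover $(\mathrm{R}_d)$ implies $(\mathrm{F}_d)$. Indeed, choose
resolutions $X'\to X$ and $Y'\to Y$ such that $f$ lifts to $Y'\to X'$. The
lift is $\LL$-acyclic by Corollary~\ref{rc}. By Lemma~\ref{fibres} the
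composite $Y'\to X$ is $\LL$-acyclic, and then so is $f$.

The main step of the induction is the next lemma.

\begin{Lemma}
\label{plt}
Assume $(\mathrm{F}_{d-1})$. Let $(Y,E+\Gamma)$ be a projective plt pair of
dimension $d$, where $E=\lfloor E+\Gamma\rfloor$ is a prime $\QQ$-Cartier
divisor. Then every resolution of $Y$ is $\LL$-acyclic over $E$.
\end{Lemma}

\begin{proof}
Let $p_0:W_0\to Y$ be a log resolution. Let $B_0$ be the sum of the strict
transform of $E+\Gamma$ and the reduced exceptional divisor. As the pair is
plt,
\[
K_{W_0}+B_0=p_0^*(K_Y+E+\Gamma)+F,
\]
where $F$ is exceptional and every exceptional divisor has positive
coefficient in $F$. By (c) there is a finite sequence of divisorial
contractions and flips over $Y$,
\[
(W_0,B_0)\dashrightarrow(W_1,B_1)\dashrightarrow\cdots
\dashrightarrow(W_r,B_r),\qquad p_i:W_i\to Y,
\]
in which the pairs are $\QQ$-factorial and dlt, and $p_r$ is small. The set
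$p_i^{-1}(E)$ is the support of the effective divisor $p_i^*E$. Each
component of this divisor is exceptional or is the strict transform of $E$,
so it is a component of $\lfloor B_i\rfloor$.

Write one step as
$W_i\xrightarrow{\,h\,}Z\xleftarrow{\,h^+}W_{i+1}$. Here $h$ is the extremal
contraction, and $h^+$ is the flip, or the identity if $h$ is divisorial. Let
$Z_E\subset Z$ be the inverse image of $E$. We show that $h$ and $h^+$ are
$\LL$-acyclic over $Z_E$. Let $\phi:(W,B)\to Z$ denote $h$, or $h^+$ in the
case of a flip. It has connected fibres and relative Picard number one.

\vspace{1mm}

{\it Step 1. Every fibre of $\phi$ over $Z_E$ lies in a single component of
$\lfloor B\rfloor$.}
Let $G$ be the pull-back of $E$ to $W$, and let $z\in Z_E$ be a closed point.
The fibre $W_z$ lies in the support of $G$, so the assertion is clear if
$W_z$ is a point. Otherwise choose a curve $R\subset W_z$. Then $G\cdot R=0$.
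The components of $G$ that miss $W_z$ have degree zero on $R$. Hence some
component $D$ of $G$ meets $W_z$ and satisfies $D\cdot R\le0$.

All curves in $W_z$ are numerically positive multiples of $R$. So every
irreducible curve in $W_z$ that meets $D$ is contained in $D$. Any two points
of $W_z$ are joined by a connected chain of curves, and therefore
$W_z\subset D$. Finally, the set of points of $Z_E$ where the assertion fails
is constructible. It has no closed point, so it is empty.

\vspace{1mm}

{\it Step 2. Let $D$ be a component of $\lfloor B\rfloor$, with Stein
factorization $D\to Z'\to Z$. Then $D\to Z'$ is $\LL$-acyclic.}
Let $D_i$ be the corresponding divisor on $W_i$, and put
$B'=D_i+(1-\epsilon)(B_i-D_i)$ for a small rational $\epsilon>0$. Then
$(W_i,B')$ is plt and $-(K_{W_i}+B')$ is $h$-ample. Choose an ample divisor
$\Lambda$ on $Z$ such that $h^*\Lambda-(K_{W_i}+B')$ is ample. Let $B''$ be a
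general effective $\QQ$-divisor in this class, with small coefficients. Then
$(W_i,B'+B'')$ is plt and $K_{W_i}+B'+B''\sim_\QQ h^*\Lambda$.

In the case of a flip, the strict transform of this pair on $W_{i+1}$ has log
canonical class $(h^+)^*\Lambda$. It has the same discrepancies, so it is plt
too. In both cases adjunction shows that $D$ is normal and carries a klt pair
whose log canonical class is a pull-back from $Z'$. By (b), $Z'$ is of klt
type.

If $\phi=h$, adjunction for $(W_i,B')$ shows that the geometric generic fibre
of $D\to Z'$ satisfies the hypothesis of (a), so it is rationally connected.
If $\phi=h^+$, then $\phi$ is small and $D\to Z'$ is birational. In both
cases $(\mathrm{F}_{d-1})$ applies to $D\to Z'$.

\vspace{1mm}

{\it Step 3. Conclusion.}
By Step 1, a geometric fibre of $\phi$ over $Z_E$ is, up to nilpotents, a
geometric fibre of some $D\to Z$. Being connected, it is a geometric fibre of
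$D\to Z'$, and it is $\LL$-acyclic by Step 2. Now let $y\in E$ be any point.
By Lemma~\ref{fibres} both maps
\[
M((W_i)_y)\to M(Z_y)\leftarrow M((W_{i+1})_y)
\]
are congruences. It therefore suffices to show that $(W_r)_y$ is
$\LL$-acyclic.

Since $p_r$ is small, $p_r^{-1}(E)$ is the strict transform $E_r$ of $E$, and
$(W_r,B_r)$ is plt. By adjunction, $E_r\to E$ is a birational morphism of
varieties of klt type of dimension $d-1$. It is $\LL$-acyclic by
$(\mathrm{F}_{d-1})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{klt}]
Normal curves are smooth, so $(\mathrm{R}_1)$ holds. Let $d\ge2$ and assume
$(\mathrm{F}_{d-1})$. It suffices to prove $(\mathrm{R}_d)$. Let $(X,\Delta)$
be a quasi-projective klt pair of dimension $d$, and let $x\in X$. After
extending the base field we may assume that $x$ is closed.

We may also assume that $X$ is projective. To see this, let $\overline{X}$ be
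a normal projective compactification, and let $V\to\overline{X}$ be a log
resolution of $\overline{X}$ and the closure of $\Delta$. Let $B_V$ be the
strict transform of that closure plus $(1-\epsilon)$ times the reduced
exceptional divisor. The klt pair $(V,B_V)$ has a log canonical model over
$\overline{X}$ \cite[Theorem 1.2]{BCHM}, which is a projective klt pair. For
small $\epsilon$ this model is isomorphic to $X$ over $X$, because over $X$
the divisor $K_V+B_V$ is the pull-back of $K_X+\Delta$ plus an effective
exceptional divisor.

Now let $\mu:Y\to X$ and $E$ be as in (d), and let $W\to Y$ be a resolution.
By Lemma~\ref{plt} the map $(W_x)_{\textup{red}}\to E$ is $\LL$-acyclic. So
$M(W_x)\to M(E)$ is a congruence by Lemma~\ref{fibres}. By adjunction and
(a), the variety $E$ is of klt type and rationally connected. Thus $E$ is
$\LL$-acyclic, by $(\mathrm{F}_{d-1})$ applied to $E\to\Spec k$. Therefore
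$W_x$ is $\LL$-acyclic.
\end{proof}

\end{document}
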